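\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ep}{\epsilon}

\numberwithin{equation}{section}

\begin{document}

\title[Scattering rigidity of products]{Scattering rigidity of the product of a ball with a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the product $D^n\times N$ of a Euclidean ball with an arbitrary closed connected Riemannian manifold is scattering rigid when $n\geq 3$, and also when $n=2$ and $N$ is flat. Croke proved this for $N=S^1$. For $n\geq 3$ the product may have conjugate points, and the geodesic flow of any closed manifold occurs in the trapped set of such a product. Nothing is assumed about the topology, convexity or trapped set of the competing manifold.

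The main step is to show that lens data determine the metric near any boundary point with two positive principal curvatures. This weakens the strict convexity hypothesis in the local theorem of Stefanov, Uhlmann and Vasy. It also gives lens rigidity for manifolds foliated from the boundary inward by convex hypersurfaces whose second fundamental forms have rank at least two.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns compact manifolds that are determined by the way geodesics enter and leave them, although some geodesics through every point never leave. Manifolds and metrics are $C^\infty$. Unless we say otherwise, the manifolds being compared are compact and connected.

Let $(M,g)$ have boundary $\partial M$ with inward unit normal $\eta$. Write $U^+\partial M$ and $U^-\partial M$ for the unit vectors $V$ at boundary points with $\langle V,\eta\rangle\geq 0$ and $\langle V,\eta\rangle\leq 0$ respectively, and $\gamma_V$ for the geodesic with initial velocity $V$. The travel time $TT(V)\in[0,\infty]$ of $V\in U^+\partial M$ is the time at which $\gamma_V$ first returns to the boundary. When it is finite we set $S(V)=\gamma_V'(TT(V))\in U^-\partial M$. We will use $S$ and $TT$ only on vectors transverse to the boundary. A geodesic that stays in $M$ for an infinite time is called trapped.

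An isometry from $\partial M$ to the boundary of a second manifold $(M_1,g_1)$ identifies $U^\pm\partial M$ with $U^\pm\partial M_1$. The two manifolds have the same \emph{scattering data} if the maps $S$ then coincide, and the same \emph{lens data} if the functions $TT$ coincide as well. We call $M$ \emph{scattering rigid} (resp.\ \emph{lens rigid}) if, whenever $M_1$ has the same scattering (resp.\ lens) data, the isometry of the boundaries extends to an isometry of the manifolds.

\begin{theorem}
\label{main}
Let $D^n$ be a closed ball in $\R^n$ and let $N$ be a closed connected Riemannian manifold of positive dimension. The product metric on $D^n\times N$ is scattering rigid in each of the following cases:
\begin{itemize}
\item[(a)] $n\geq 3$ and $N$ is arbitrary;
\item[(b)] $n=2$ and $N$ is flat.
\end{itemize}
\end{theorem}

The case $N=S^1$, $n\geq 2$, is the main theorem of Croke \cite{Cr14}. Manifolds with trapped geodesics need not be rigid: sliding a rotationally symmetric bulge along a flat cylinder changes the metric but not the lens data \cite{Cr91}.

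Several other rigidity theorems allow trapping. Croke and Herreros \cite{CH} proved lens rigidity for certain surfaces, among them the flat cylinder. When the trapped set is hyperbolic, the boundary is strictly convex and there are no conjugate points, Guillarmou \cite{Gu} proved deformation rigidity. In that setting there are also results for nearby metrics \cite{CGL} and for analytic metrics \cite{GGJ}. Stefanov and Uhlmann \cite{SU09} allow both trapping and conjugate points, but compare only metrics close to a generic one. The closest global result is due to Stefanov, Uhlmann and Vasy \cite{SUV21}. In dimension at least three they recover the metric from lens data near a strictly convex boundary point, and globally if there is a foliation by strictly convex hypersurfaces. Their theorems do not apply to $D^n\times N$. No boundary point is strictly convex, and no strictly convex foliation by level sets can cover one of the closed totally geodesic submanifolds $\{x\}\times N$. The trapped set is not hyperbolic either.

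Croke's proof shows that the trapped set of $M_1$ has measure zero. It depends on the fact that geodesics minimize in the universal cover, which fails for general $N$. For part (a) we instead extend an isometry inward from the boundary, one level set at a time, as in \cite{SUV21}. The difficulty is to cross a hypersurface that is strictly convex in only two directions (Proposition \ref{cont}). We do so by proving an exponentially weighted estimate for the linearized problem, in which any fixed loss of derivatives and of powers of the large parameter is acceptable. Since the linearization error is quadratic, we obtain an inequality between the weighted norms of the difference of the metrics at two values of the parameter. Iterating it turns vanishing to infinite order into vanishing on an open set. This iteration takes the place of the pseudolinearization and the sharp normal gauge estimates of \cite{SUV21}.

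A number of the ingredients are borrowed. Nearly tangent geodesics with exponential weights were introduced by Uhlmann and Vasy \cite{UV}, and applied to tensors with a weighted solenoidal gauge in \cite{SUV18}. Our weight and anisotropic scaling are those used for functions by Vasy \cite{Va}. The observation that ellipticity only requires each covector to be conormal to some available geodesic is used in \cite{SU09}. Combining a quadratic error with interpolation is a device used for nearby metrics in \cite{SU05,SU09}. The proof of part (b) follows the plan of \cite{Cr14}.

The argument for part (a) makes little use of the product structure. In Section \ref{gens} we state the local theorem and the foliation theorem that it gives. In particular, for $n\geq3$ the ball $D^n$ may be replaced by a ball in any complete simply connected manifold of nonpositive curvature. For $N=S^1$ this was obtained in \cite{Cr14} only when that manifold splits off a line. We do not settle the case $n=2$ with $N$ not flat, nor the case $n=1$.

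\section{The $D^n\times N$ for $n\geq 3$ case}
\label{highdim}

In this section we prove Theorem \ref{main}(a), apart from Proposition \ref{cont}, which is proved in Section \ref{continuation}. After scaling, $D^n$ is the unit ball. Throughout, $(M_1,g_1)$ has the same scattering data as $(M,g)$, the two boundaries are identified, and $d=\dim M$. Statements that will be needed again are made for general $M$.

A \emph{chord} of $M$ is a unit speed geodesic segment that meets $\partial M$ exactly at its two endpoints, and does so transversally. Its \emph{partner} is the chord of $M_1$ with the same initial vector, and hence the same final vector. By transversality, the initial vectors of chords form an open set on which chords and partners vary smoothly. The \emph{delay} of a chord is the length of its partner minus its own length. The first variation formula expresses the derivative of either length in terms of the initial and final vectors. Thus the delay is locally constant (see \cite{Mi}).

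We take the second fundamental form $\II$ of $\partial M$ to be positive for a Euclidean ball, and call a unit vector $V$ tangent to $\partial M$ \emph{convex} if $b=\II(V,V)>0$. For such a $V$ and small $a>0$ put $V_a=\sqrt{1-a^2}\,V+a\eta$. The distance from $\gamma_{V_a}(t)$ to the boundary is $at-\frac b2t^2+O(at^2+t^3)$. So $\gamma_{V_a}$ is a chord, and
\begin{equation}
\label{short}
TT(V_a)=\frac{2a}{b}+O(a^2),\qquad \langle S(V_a),\eta\rangle=-a+O(a^2).
\end{equation}

\begin{lemma}
\label{lensdata}
If $M=D^n\times N$ with $n\geq 2$, then $M_1$ has the same lens data as $M$.
\end{lemma}

{\bf Proof:} Every transverse inward vector starts a chord of $M$, and these vectors form a connected set. So the delay is constant. The geodesic flow of $\partial M=S^{n-1}\times N$ is not periodic, meaning that for no $T>0$ is its time $T$ map the identity. Indeed, a geodesic whose $S^{n-1}$ component has small positive speed has not closed up at time $T$. Now apply the following sublemma. \qed

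\begin{sublemma}
\label{delay}
Let $\Sigma$ be a component of $\partial M$ whose geodesic flow is not periodic and on which $\II$ is positive semidefinite and nowhere zero. Suppose there is a constant $\Delta$ such that, for each convex $V\in U\Sigma$, the chord $\gamma_{V_a}$ has delay $\Delta$ for all small $a>0$. Then $\Delta=0$.
\end{sublemma}

{\bf Proof:} By \eqref{short}, $\Delta\geq 0$. Suppose $\Delta>0$. Embed $M_1$ isometrically in a closed manifold of the same dimension, with geodesic flow $\phi_t$. For convex $V$ we have
\begin{equation}
\label{return}
\phi_{\Delta+TT(V_a)}(V_a)=S(V_a),
\end{equation}
where $TT$ is the travel time in $M$. Letting $a\to0$ shows that $\phi_\Delta(V)=V$ and that the closed $g_1$ geodesic through $V$ lies in $M_1$. Convex vectors are dense in $U\Sigma$, so $\phi_\Delta$ fixes $U\Sigma$ pointwise.

Let $u$ be the signed $g_1$ distance to $\Sigma$, positive inside $M_1$, regarded as a function on the unit tangent bundle. Let $\mathcal X$ generate $\phi_t$ and put $\dot u=\mathcal Xu$. Then $U\Sigma$ is the regular level set $\{u=\dot u=0\}$. Fix a convex $V$ and set $b_1=(\mathcal X\dot u)(V)$. We have $b_1\geq0$ because the geodesic through $V$ stays in $M_1$.

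Let $\mathcal Y=\frac{d}{da}V_a|_{a=0}$, so that $du(\mathcal Y)=0$ and $d\dot u(\mathcal Y)=1$. The vector $\mathcal X-b_1\mathcal Y$ at $V$ is tangent to $U\Sigma$, so $d\phi_\Delta$ fixes it. It also fixes $\mathcal X$. If $b_1>0$ it therefore fixes $\mathcal Y$. Applying $\dot u$ to \eqref{return} and differentiating at $a=0$ with the help of \eqref{short} then gives
$$1+\frac{2b_1}{b}=-1,$$
which is impossible. Hence $b_1=0$ for a dense set of $V$, so $\Sigma$ is totally geodesic in $M_1$. But then $\phi_t$ restricts to the geodesic flow of $\Sigma$, and that flow has period $\Delta$. This is a contradiction. \qed

\medskip

The next lemma is known \cite{LSU,SU09}. We include the short argument, which is essentially that of \cite{LSU}.

\begin{lemma}
\label{jets}
Suppose that $M$ and $M_1$ have the same lens data and that there is a convex vector at each point of $\partial M$. Then $g$ and $g_1$, each written in its own boundary normal coordinates, agree to infinite order along the boundary.
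\end{lemma}

{\bf Proof:} Identify collars of the boundary by these coordinates, and let $u$ be the distance to the boundary. The difference $g_1-g$ has only tangential components and vanishes at $u=0$. Suppose $g_1-g=u^kf$ with $k\geq1$ and $f$ smooth. Let $V$ be convex. For small $a$, the chord $\gamma_{V_a}$ and its partner are short, have velocities close to $V$, and have the same endpoints and the same length. Each is minimizing in its own metric. If $f(V,V)<0$, the chord is shorter than its partner in the metric $g_1$. If $f(V,V)>0$, the partner is shorter than the chord in the metric $g$. So $f(V,V)=0$ for an open set of directions at each boundary point. Thus $f$ vanishes on the boundary, and $k$ can be replaced by $k+1$. \qed

\medskip

The following proposition lets us push an isometry across a hypersurface.

\begin{proposition}
\label{cont}
Let $g=dr^2+h_r$ and $\hat g=dr^2+\hat h_r$ be metrics defined near a point $p\in\{0\}\times\Sigma$ of $\R\times\Sigma$, and equal where $r\geq0$. Suppose that the $g$ Hessian of $r$ is positive definite on a two dimensional subspace $\Pi\subset T_p\Sigma$. Suppose also that the unit circle of $\Pi$ has a neighborhood $\mathcal V$ in $T(\R\times\Sigma)$ with the following property:
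\begin{itemize}
\item[$(*)$] if $\gamma$ is a sufficiently short $g$ geodesic, defined on $[t_1,t_2]$, with velocities in $\mathcal V$ and both endpoints in $\{r>0\}$, then the $\hat g$ geodesic $\hat\gamma$ with $\hat\gamma'(t_1)=\gamma'(t_1)$ satisfies $\hat\gamma(t_2)=\gamma(t_2)$.
\end{itemize}
Then $\hat g=g$ in a neighborhood of $p$.
\end{proposition}

On $M=D^n\times N$ let $\rho$ be the norm of the $D^n$ coordinate. For $n\geq3$ it has the following properties.
\begin{itemize}
\item[(P1)] The function $\rho:M\to[0,1]$ is continuous, and is smooth without critical points where it is positive. Moreover $\rho^{-1}(1)=\partial M$ and $\rho^{-1}(0)$ is nowhere dense.
\item[(P2)] At each point where $\rho>0$, the Hessian of $\rho$ is positive definite on some two dimensional subspace tangent to the level set.
\item[(P3)] If a geodesic $\gamma$ has $\rho\circ\gamma>0$ and $(\rho\circ\gamma)'>0$ at some time, then it goes on to reach $\partial M$, and $(\rho\circ\gamma)'$ stays positive up to and including that moment.
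\end{itemize}
Theorem \ref{main}(a) therefore follows from Lemma \ref{lensdata} and the next proposition.

\begin{proposition}
\label{strip}
If $M$ carries a function satisfying {\rm (P1)--(P3)}, then $M$ is lens rigid.
\end{proposition}

{\bf Proof:} We first note that every interior point $p$ lies on a chord. If $\rho(p)>0$, take a direction in the subspace given by (P2) and apply (P3) to both halves of the geodesic. If $\rho(p)=0$, then by (P1) there is a small $W\in T_pM$ with $\rho(\exp_p(\pm W))>0$, and again (P3) applies to both halves.

Let $M_1$ have the same lens data as $M$. By Lemma \ref{jets} we can attach the same open exterior collar to $M$ and to $M_1$ and obtain smooth Riemannian manifolds $M^+$ and $M_1^+$. Extend $\rho$ so that the collar is $\{\rho>1\}$, and prolong all chords and partners slightly into the collar. Call $c\in[0,1]$ \emph{good} if there is a local isometry $\Phi:\{\rho>c\}\to M_1^+$ that is the identity on the collar. Thus $1$ is good.

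If $c$ is good and $\gamma$ is a chord with partner $\gamma_1$, then
\begin{equation}
\label{partner}
\Phi(\gamma(t))=\gamma_1(t)\quad\text{whenever }\rho(\gamma(t))>c.
\end{equation}
Indeed, by (P3) every component of $\{t:\rho(\gamma(t))>c\}$ contains one of the two ends of $\gamma$. On that component $\Phi\circ\gamma$ and $\gamma_1$ are geodesics, and they agree in the collar because the lens data agree. In particular $\Phi$ is unique, so the infimum of the good numbers is good. From now on $c$ denotes this infimum.

We claim that $\Phi$ extends smoothly to $\{\rho\geq c\}$, which is the closure of $\{\rho>c\}$. This is clear if $c=1$. Otherwise let $\rho(p)=c$, and extend the direction of a chord through $p$ to a unit vector field near $p$. This writes each nearby point $q$ as $\gamma^q(t(q))$, where the chord $\gamma^q$ and the time $t(q)$ depend smoothly on $q$. By \eqref{partner}, the map $q\mapsto\gamma^q_1(t(q))$ is a smooth local extension of $\Phi$, which proves the claim. The extension has isometric differential on $\{\rho\geq c\}$ by continuity. By construction it takes interior points of $M$ to interior points of $M_1$.

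Suppose $c>0$. Let $\Sigma=\rho^{-1}(c)$ and $\nu=\nabla\rho/|\nabla\rho|$. For $q\in\Sigma$ and small $|r|$ put
$$\Phi(\exp_q(r\nu))=\exp_{\Phi(q)}(r\,d\Phi(\nu)).$$
This agrees with the previous map for $r\geq0$ and is a local diffeomorphism near $\Sigma$. By the Gauss lemma, $g$ and $\hat g=\Phi^*g_1$ have the form required in Proposition \ref{cont}. Given $p\in\Sigma$, take $\Pi$ from (P2). Choose $\mathcal V$ so that the Hessian of $r$ is positive on it, and so that its base points lie well inside a neighborhood of $p$ on which $\Phi$ is injective.

Let $\gamma$ be as in $(*)$; we may assume that it has unit speed. If it does not enter $\{r<0\}$, then $\hat\gamma=\gamma$. Otherwise, since $r\circ\gamma$ is strictly convex, it crosses $\Sigma$ transversally on the way in and on the way out. By (P3) it is then part of a prolonged chord. By \eqref{partner}, the geodesic $\Phi\circ\hat\gamma$ has the same velocity at time $t_1$ as the partner $\gamma_1$. Hence $\Phi(\hat\gamma(t_2))=\gamma_1(t_2)=\Phi(\gamma(t_2))$, and $(*)$ holds. Proposition \ref{cont} shows that $\Phi$ is a local isometry near each point of the compact set $\Sigma$. This contradicts the choice of $c$.

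Thus $c=0$, and $\Phi$ restricts to a local isometry $M\to M_1$ that takes interior to interior and is the identity on the boundary. By compactness it is a covering map. A boundary point has just one preimage, so $\Phi$ is an isometry. \qed

\section{Continuation across a hypersurface}
\label{continuation}

In this section we prove Proposition \ref{cont}. We begin with the linear estimate, which involves only a connection.

Write points of $\R^d=\R\times\R^{d-1}$, $d\geq3$, as $z=(x,y)$ and vectors as $v=(v^0,v')$. The index $0$ refers to $x$, and norms are Euclidean. Fix a symmetric bilinear form $B$ on $\R^{d-1}$ that is positive definite on a two dimensional subspace $\Pi\subset\{0\}\times\R^{d-1}$. Fix also $\beta>0$ and an open set $\mathcal O=-\mathcal O\subset S^{d-1}$, containing the unit circle of $\Pi$, on which $|v'|\geq\frac12$ and $B(v',v')\geq3\beta$.

Let $\Gamma^k_{ij}$ be the Christoffel symbols of a torsion free connection on $\R^d$. We assume that they are bounded together with all their derivatives, and that $\Gamma^k_{00}=0$ for all $k$. Put $B_z=-(\Gamma^0_{ij}(z))_{i,j\geq1}$. This is the Hessian of $x$ restricted to the level set through $z$. For $v\in\mathcal O$ let $\gamma=\gamma_{z,v,\ep}$ be the geodesic with $\gamma(0)=z$ and $\gamma'(0)=(\ep v^0,v')$. If $|B_z-B|\leq\beta$ everywhere and $t_0$ and $\ep$ are small, then $(x\circ\gamma)''\geq\beta$ for $|t|\leq 2t_0$. For these $t$ we get
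\begin{equation}
\label{parabola}
x(\gamma(t))-x(z)\geq-\ep|t|+\frac{\beta t^2}2\geq-\frac{\ep^2}{\beta}+\frac{\beta t^2}4 .
\end{equation}
Fix an even function $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For a symmetric $2$-tensor field $f$ define
$$I_\ep f(z,v)=\int\psi(t/t_0)\,f(\gamma'(t),\gamma'(t))\,dt,\qquad\gamma=\gamma_{z,v,\ep}.$$

\begin{lemma}
\label{weighted}
There is a $\delta\in(0,\beta]$, depending only on $B$, $\beta$ and $\mathcal O$, with the following property. Suppose that $|B_z-B|\leq\delta$ for all $z$ and that $t_0$ is sufficiently small. Then there are $C$ and $k$ such that, for all small $\ep>0$ and all smooth $f$ supported in the unit ball with $f_{0j}=0$ for every $j$,
$$\sup_z e^{x/\ep^2}|f(z)|\leq C\ep^{-2k}\sup_{z\in\R^d,\ v\in\mathcal O,\ |\alpha|\leq d+3}e^{x/\ep^2}|\partial_z^\alpha I_\ep f(z,v)|.$$
\end{lemma}

We prepare for the proof by rescaling. Below, $s=d+2$ and $\|\cdot\|_s$ is the norm of the Sobolev space $H^s(\R^d)$. Constants called $C_0$ do not depend on $\Gamma$, $\delta$ or $t_0$. No constant depends on $\ep$.

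Let $\Lambda=\mathrm{diag}(\ep^2,\ep,\dots,\ep)$ and introduce coordinates $Z=(X,Y)$ by $z=\Lambda Z$. The new Christoffel symbols are $\tilde\Gamma^k_{ij}(Z)=\Lambda_i\Lambda_j\Lambda_k^{-1}\Gamma^k_{ij}(\Lambda Z)$. Thus $(\tilde\Gamma^0_{ij})_{i,j\geq1}=-B_{\Lambda Z}$. All the other symbols are $O(\ep)$, and so are the derivatives of positive order of every symbol. The geodesic through $Z$ with velocity $v$ is $\sigma(t)=\Lambda^{-1}\gamma_{\Lambda Z,v,\ep}(\ep t)$. For even $\chi\in C_c^\infty(\mathcal O)$, symmetric $2$-tensor fields $F$ and $1$-forms $w$, define
\begin{align*}
A_\chi F(Z)&=\int_{S^{d-1}}\!\int_\R\chi(v)\psi(\ep t/t_0)\,e^{X-X(\sigma(t))}F(\sigma'(t),\sigma'(t))\,dt\,dv,\\
Lw&=e^X\,\mathrm{Sym}\,\nabla(e^{-X}w).
\end{align*}

We compare these with the operators $A^0_\chi$ and $L^0$ of the model connection, whose only nonzero symbols are $(\tilde\Gamma^0_{ij})_{i,j\geq1}=-B$. In $A^0_\chi$ the factor $\psi$ is omitted. The model geodesics are the translates of the parabolas
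$$\sigma_v(t)=\big(v^0t+\tfrac12B(v',v')t^2,\ v't\big).$$
So the model operators are Fourier multipliers. With $\theta=i\zeta-(1,0,\dots,0)$ and $\odot$ the symmetrized tensor product, their symbols are
$$a_\chi(\zeta)T=\iint\chi(v)e^{\theta\cdot\sigma_v(t)}\,T(\sigma_v'(t),\sigma_v'(t))\,dt\,dv,\qquad l(\zeta)w=\theta\odot w+w_0B.$$
Here $T$ is a complex symmetric matrix, and $B$ is extended by zero in the row and column of index $0$. The difference $L-L^0$ is multiplication by a matrix function, and its norm on $H^s$ is at most $C_0\delta+C\ep$.

\begin{sublemma}
\label{kernel}
We have
\begin{equation}
\label{close}
\|(A_\chi-A_\chi^0)F\|_{s+1}\leq(C_0\delta+C\ep)\|F\|_s
\end{equation}
and, for $w\in H^{s+1}$,
\begin{equation}
\label{potential}
\|A_\chi Lw\|_{s+1}\leq C\ep\|w\|_0.
\end{equation}
Moreover, as $|\zeta|\to\infty$,
\begin{equation}
\label{symbol}
|\zeta|\,a_\chi(\zeta)T=2\pi\int_{S^{d-1}\cap\zeta^\perp}\chi(v)T(v,v)\,dv+O(|T|/|\zeta|).
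\end{equation}
\end{sublemma}

{\bf Proof:} We use the following standard fact. Suppose that
\begin{equation}
\label{bound}
|\partial_Z^\alpha\partial_W^\mu K(Z,W)|\leq\tau\,|W|^{1-d-|\mu|}e^{-c|W|}
\end{equation}
for all $\alpha,\mu$ up to a sufficiently high order, depending on $d$. Then the operator $F\mapsto\int K(Z,W)F(Z+W)\,dW$ has norm at most $C(c,d)\tau$ from $H^s$ to $H^{s+1}$. Indeed, cutting the integral at $|W|\approx(1+|\zeta|)^{-1}$ and integrating by parts shows that $\int K(Z,W)e^{i\zeta\cdot W}dW$ satisfies the estimates of a symbol of order $-1$. The bound is then the Sobolev continuity of pseudodifferential operators \cite[Chapter VI]{St}.

To find the kernel of $A_\chi$, let $P(z,W)$ and $Q(z,W)$ be the initial and final velocities, in the original coordinates, of the short geodesic on $[0,1]$ from $z$ to $z+W$. They are defined for $|W|<r_0$, with $r_0$ independent of $z$. By Taylor's theorem,
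$$P=W+p(z,W)(W,W),\qquad Q=W+q(z,W)(W,W),$$
where the bilinear maps $p$ and $q$ are smooth with bounded derivatives, and $p(z,0)=-q(z,0)=\frac12\Gamma(z)$. In the new coordinates the initial velocity is
$$P_\ep(z,W)=\Lambda^{-1}P(z,\Lambda W)=W+\ep^2\Lambda^{-1}p(z,\Lambda W)(\ep^{-1}\Lambda W,\ep^{-1}\Lambda W),$$
and there is a similar formula for the final velocity $Q_\ep$. The matrices $\ep^2\Lambda^{-1}$ and $\ep^{-1}\Lambda$ are polynomial in $\ep$. So on $|\Lambda W|<r_0$ the functions $P_\ep$ and $Q_\ep$ are smooth in $(z,W,\ep)$ down to $\ep=0$. They vanish at $W=0$, and each of their derivatives is bounded by a polynomial in $|W|$. At $\ep=0$ they equal $(W^0\mp\frac12B_z(W',W'),W')$.

In the integral defining $A_\chi$, the two signs of $t$ contribute equally. For $t>0$ substitute $W=\sigma(t)-Z$, so that $tv=P_\ep$ and $t\sigma'(t)=Q_\ep$. The kernel is then $K(\Lambda Z,W,\ep)$, where
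$$K(z,W,\ep)T=2e^{-W^0}\chi\Big(\frac{P_\ep}{|P_\ep|}\Big)\,\psi\Big(\frac{\ep|P_\ep|}{t_0}\Big)\,\frac{|\det\partial_WP_\ep|}{|P_\ep|^{d+1}}\;T(Q_\ep,Q_\ep).$$
Since $|\Lambda P_\ep|\leq\ep|P_\ep|$ and $t_0$ is small, this vanishes for $|\Lambda W|\geq r_0/2$, and we extend it by zero. On its support, with $t=|P_\ep|$, the geodesic equation and \eqref{parabola} give
$$|W|\leq C(t+t^2),\qquad W^0\geq-\frac1\beta+\frac{\beta t^2}4.$$
Hence $e^{-W^0}\leq Ce^{-2c|W|}$ and $|P_\ep|\geq c\min(|W|,1)$ there, for some $c>0$. It follows that $K$, and each of its derivatives in $z$ and $\ep$, satisfies \eqref{bound} uniformly in $\ep$. In particular $K(\Lambda Z,W,\ep)-K(\Lambda Z,W,0)$ satisfies \eqref{bound} with $\tau=C\ep$.

Next, $K(z,W,0)=K_{B_z}(W)$, where $K_{B'}$ is the kernel of the model operator built from a form $B'$. For $|B'-B|\leq\beta$, the same reasoning bounds $K_{B'}$ and its derivatives in $B'$, with constants independent of $\Gamma$. Each $Z$ derivative of $B_{\Lambda Z}$ is $O(\ep)$. So $K_{B_{\Lambda Z}}-K_B$ satisfies \eqref{bound} with $\tau=C_0\delta+C\ep$ and with $c$ independent of $\Gamma$. This proves \eqref{close}.

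Along a geodesic, $e^{-X(\sigma)}(Lw)(\sigma',\sigma')$ is the derivative of $e^{-X(\sigma)}w(\sigma')$. Therefore
$$A_\chi Lw(Z)=-\frac{\ep}{t_0}\iint\chi(v)\psi'(\ep t/t_0)\,e^{X-X(\sigma(t))}w(\sigma'(t))\,dt\,dv.$$
The same substitution gives a kernel satisfying \eqref{bound} with $\tau=C\ep$. For small $\ep$ it vanishes when $|W|\leq1$, since $|P_\ep|\geq t_0/\ep$ on its support. Differentiating under the integral and using Young's inequality gives \eqref{potential}.

Finally, near $W=0$ the kernel $K_B(W)T$ equals
$$2\chi(W/|W|)\,|W|^{-d-1}T(W,W)$$
plus a term whose derivatives of order $j$ are $O(|W|^{2-d-j})$. The Fourier transform of the displayed term is $\iint\chi(v)T(v,v)e^{it\zeta\cdot v}\,dt\,dv$, which is $|\zeta|^{-1}$ times the main term of \eqref{symbol}. The rest contributes $O(|\zeta|^{-2})$. \qed

\medskip

The next sublemma is the place where two convex directions are needed. We write $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$.

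\begin{sublemma}
\label{model}
The operator $(L^0)^*L^0:H^{s+1}\to H^{s-1}$ is invertible. There are even functions $\chi_1,\dots,\chi_J\in C_c^\infty(\mathcal O)$, depending only on $B$ and $\mathcal O$, such that
$$\|G\|_s\leq C_0\sum_j\|A^0_{\chi_j}G\|_{s+1}\quad\text{for all $G\in H^s$ with }(L^0)^*G=0.$$
\end{sublemma}

{\bf Proof:} Compactify the $\zeta$ space by adding a sphere of directions $\omega$ at infinity. The symbol $\langle\zeta\rangle^{-1}l(\zeta)$ extends continuously, with value $w\mapsto i\omega\odot w$ at $\omega$. This limit is injective. For finite $\zeta$ we have
\begin{equation}
\label{triangular}
(lw)_{00}=\theta_0w_0,\qquad 2(lw)_{0j}=\theta_0w_j+\theta_jw_0\quad(j\geq1),
\end{equation}
and $\theta_0\neq0$, so $l(\zeta)$ is injective too. By compactness $|l(\zeta)w|\geq c\langle\zeta\rangle|w|$, which proves the first statement.

By \eqref{symbol}, each $\langle\zeta\rangle a_\chi(\zeta)$ also extends continuously. We claim that at every point of the compactification, a matrix $T$ annihilated by all of these symbols lies in the range of $\langle\zeta\rangle^{-1}l$.

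At a finite point, integration by parts in $t$ gives $a_\chi l=0$. By \eqref{triangular} we may subtract some $lw$ from $T$ and assume that $T_{0j}=0$ for all $j$. Then
$$a_\chi(\zeta)T=\int\chi(v)\,T(v',v')\Big(\int e^{\theta\cdot\sigma_v(t)}dt\Big)dv.$$
The inner integral is even in $v$. It is a convergent complex Gaussian integral, so it is never zero. Thus $T(v',v')=0$ for all $v$ in the open set $\mathcal O$, and $T=0$.

At a point $\omega$ at infinity, \eqref{symbol} gives $T(v,v)=0$ for all $v\in\mathcal O\cap\omega^\perp$. This set is open in the unit sphere of $\omega^\perp$. It is nonempty because the two dimensional space $\Pi$ meets the hyperplane $\omega^\perp$ in at least a line. So the quadratic form $T$ vanishes on $\omega^\perp$, which means that $T=i\omega\odot w$ for some $w$. This proves the claim.

The range of a matrix meets the kernel of its adjoint only in $0$. So at each point, $\langle\zeta\rangle^{-1}l^*$ and finitely many of the $\langle\zeta\rangle a_\chi$ have no common kernel. This condition is open, so by compactness one finite family $\chi_j$ works everywhere, and
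$$|T|\leq C_0\Big(\langle\zeta\rangle\sum_j|a_{\chi_j}(\zeta)T|+\langle\zeta\rangle^{-1}|l(\zeta)^*T|\Big).$$
The second statement now follows from Plancherel's theorem. \qed

\medskip

{\bf Proof of Lemma \ref{weighted}:} Let $F=e^X\Lambda^*f$, so that $F_{0j}=0$. We take $\delta$ small compared with the constants $C_0$, and then $\ep$ small. The operator $(L^0)^*L:H^{s+1}\to H^{s-1}$ is then a small perturbation of $(L^0)^*L^0$, and is invertible. So we can write
$$F=G+Lw,\qquad(L^0)^*G=0,\qquad w\in H^{s+1}.$$
Apply Sublemma \ref{model} to $G$, absorb the error in \eqref{close}, and use \eqref{potential}. This gives
\begin{equation}
\label{G}
\|G\|_s\leq C\sum_j\|A_{\chi_j}G\|_{s+1}\leq C\sum_j\|A_{\chi_j}F\|_{s+1}+C\ep\|w\|_0 .
\end{equation}
Since $F_{0j}=0$ and $\tilde\Gamma^k_{00}=0$, we have
\begin{align*}
(\partial_X-1)w_0&=-G_{00},\\
(\partial_X-1)w_j&=-2G_{0j}-\partial_jw_0+2\sum_k\tilde\Gamma^k_{0j}w_k\qquad(j\geq1).
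\end{align*}
The inverse of $\partial_X-1$ has norm $1$ on every Sobolev space, and $\tilde\Gamma^k_{0j}$ is $O(\ep)$ together with its derivatives. Hence $\|w\|_{s-1}\leq C\|G\|_s$, and so $\|F\|_{s-2}\leq C\|G\|_s$. The last term of \eqref{G} can now be absorbed. By the Sobolev inequality,
$$\sup|F|\leq C\|F\|_d\leq C\sum_j\|A_{\chi_j}F\|_{d+3}.$$
Finally, $|F(Z)|\geq\ep^4e^X|f(\Lambda Z)|$ and
$$A_\chi F(Z)=\ep\,e^X\int\chi(v)\,I_\ep f(\Lambda Z,v)\,dv.$$
The last function is supported in a set of volume $O(\ep^{-d-1})$. Since $X=x/\ep^2$, the lemma follows. \qed

\medskip

We now turn to the nonlinear problem.

\begin{lemma}
\label{quadratic}
In the setting of Proposition \ref{cont}, fix coordinates near $p$ and put $f=\hat g-g$. If $\gamma$ is as in $(*)$ and lies close to $p$, then
$$\Big|\int_{t_1}^{t_2}f(\gamma',\gamma')\,dt\Big|\leq C\sup_\gamma\,(|f|+|\partial f|)^2.$$
\end{lemma}

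{\bf Proof:} Let $\tau=\sup_\gamma(|f|+|\partial f|)$. The curve $\gamma$ satisfies the geodesic equation of $\hat g$ up to an error $O(\tau)$, so Gronwall's inequality gives $\|\gamma-\hat\gamma\|_{C^1}\leq C\tau$. For a curve $c$ on $[t_1,t_2]$ let $E(c)=\int g(c',c')\,dt$ and $\hat E(c)=\int\hat g(c',c')\,dt$. The curves $\gamma$ and $\hat\gamma$ have the same endpoints, and $\hat\gamma$ is critical for $\hat E$. By Taylor's theorem, $\hat E(\gamma)-\hat E(\hat\gamma)=O(\tau^2)$. They also start with the same velocity at a point where the metrics agree, so $\hat E(\hat\gamma)=E(\gamma)$. The integral in the lemma is $\hat E(\gamma)-E(\gamma)$. \qed

\medskip

{\bf Proof of Proposition \ref{cont}:} Choose coordinates $y$ on $\Sigma$ that are centered at $p$ and orthonormal there. Put $x=r-\kappa|y|^2$, with $\kappa>0$ so small that the Hessian of $x$ at $p$ is still positive definite on $\Pi$. In the coordinates $z=(x,y)$ we have $\partial_x=\partial_r$. So the Christoffel symbols of $g$ satisfy $\Gamma^k_{00}=0$, and $(\hat g-g)_{0j}=0$.

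Let $B=B_0$. Choose $\beta$ and $\mathcal O$ as above, with $\mathcal O$ so small that the vectors $(\ep v^0,v')$ at $p$, for $v\in\overline{\mathcal O}$ and $0\leq\ep\leq1$, lie in $\mathcal V$. Take $\delta$ from Lemma \ref{weighted}. Let $\vartheta$ be a cutoff function, with values in $[0,1]$, that equals $1$ on a ball $U$ about $0$. Replace $\Gamma$ by $\Gamma(0)+\vartheta(\Gamma-\Gamma(0))$ and put $f=\vartheta(\hat g-g)$. If the support of $\vartheta$ is small enough, Lemma \ref{weighted} applies. Note that
\begin{equation}
\label{support}
\mathrm{supp}\,f\subset\{x\leq-\kappa|y|^2\}.
\end{equation}
Fix $t_0$ small enough for Lemma \ref{weighted}. We also require that, for $|z|\leq t_0$, the geodesics $\gamma_{z,v,\ep}|_{[-2t_0,2t_0]}$ lie in $U$, have velocities in $\mathcal V$, and are short enough and close enough to $p$ for Lemma \ref{quadratic}.

Suppose that $x(z)\geq-\xi_0$ and that $\gamma=\gamma_{z,v,\ep}$ meets the support of $f$ at a time $t\in[-2t_0,2t_0]$. By \eqref{parabola} and \eqref{support},
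$$-\xi_0-\frac{\ep^2}\beta+\frac{\beta t^2}4\leq x(\gamma(t))\leq-\kappa|y(\gamma(t))|^2 .$$
So $|t|$ and $|\gamma(t)|$ are small if $\xi_0$ and $\ep$ are. We can therefore fix $\xi_0>0$ such that, for all small $\ep$, this forces $|t|<t_0$ and $|z|<t_0$, and such that \eqref{parabola} gives $x(\gamma(\pm t_0))>0$. Since $r\geq x$, Lemma \ref{quadratic} applies to $\gamma|_{[-t_0,t_0]}$, and the integral in that lemma is $I_\ep f(z,v)$. If $\gamma$ misses the support of $f$, then $I_\ep f(z,v)=0$. In either case, using \eqref{parabola} again,
\begin{equation}
\label{square}
\sup_{x\geq\xi}|I_\ep f(\cdot,v)|\leq C\sup_{x\geq\xi-\ep^2/\beta}(|f|+|\partial f|)^2\qquad(\xi\geq-\xi_0,\ v\in\mathcal O).
\end{equation}

We use the Landau--Kolmogorov interpolation inequality on a half space $H=\{x\geq\xi\}$:
$$\sup_H|\partial^\alpha u|\leq C_j\,\big(\sup_H|u|\big)^{1-|\alpha|/j}\,\|u\|_{C^j(H)}^{|\alpha|/j},\qquad|\alpha|\leq j.$$
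The constant does not depend on $\xi$. Put $m(\xi)=\sup_{x\geq\xi}|f|$. Taking $u=f$ and $j=8$ bounds the right side of \eqref{square} by $Cm(\xi-\ep^2/\beta)^{7/4}$. Each $z$ derivative of $I_\ep f$ is bounded uniformly in $z$, $v$ and $\ep$. So we may take $u=I_\ep f(\cdot,v)$ and $j=7(d+3)$ to get
\begin{equation}
\label{threehalves}
|\partial_z^\alpha I_\ep f(z,v)|\leq C\,m(x-\ep^2/\beta)^{3/2}\qquad(x\geq-\xi_0,\ |\alpha|\leq d+3).
\end{equation}
For $x<-\xi_0$ we use only that the left side is bounded.

For $\lambda>0$ define
$$\Omega(\lambda)=e^{-\xi_0\lambda}+\sup_ze^{\lambda x}|f(z)|.$$
Then $m(\xi)^{3/2}\leq e^{-\lambda\xi}\,\Omega(2\lambda/3)^{3/2}$ for every $\xi$, and $e^{-\xi_0\lambda}\leq\Omega(2\lambda/3)^{3/2}$. Lemma \ref{weighted} and \eqref{threehalves}, with $\ep^2=1/\lambda$, therefore give
$$\Omega(\lambda)\leq C\lambda^k\,\Omega(2\lambda/3)^{3/2}$$
for all large $\lambda$. The function $\Omega_1(\lambda)=\lambda^{2k+2}\Omega(\lambda)$ thus satisfies
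$$\Omega_1(\lambda)\leq C\lambda^{-1}\Omega_1(2\lambda/3)^{3/2}\leq\Omega_1(2\lambda/3)^{3/2}$$
for all large $\lambda$.

Since $f$ is smooth, compactly supported and zero for $x\geq0$, we have $|f|\leq C_j|x|^j$ for every $j$. So $\Omega$ decays faster than any power of $\lambda$, and there is a $\lambda_0$, as large as we like, with $\Omega_1(\lambda_0)\leq e^{-1}$. Put $\lambda_i=(3/2)^i\lambda_0$. By induction, $\Omega(\lambda_i)\leq\Omega_1(\lambda_i)\leq e^{-\lambda_i/\lambda_0}$. Hence
$$|f(z)|\leq e^{-\lambda_i(x+1/\lambda_0)}\qquad\text{for all }i.$$
It follows that $f=0$ on $\{x>-1/\lambda_0\}$, which is a neighborhood of $p$. \qed

\section{The $D^2\times N$ for $N$ flat case}
\label{flat}

When $n=2$ the boundary has only one positive principal curvature, so Proposition \ref{cont} is not available. Following \cite{Cr14}, we use Busemann functions to show that $M_1$ has no conjugate points. We then apply the theorem of Burago and Ivanov \cite{BI} that a Riemannian torus without conjugate points is flat. The argument in \cite{Cr14} needs the level sets of these functions to meet the universal cover of $M_1$ in compact sets, which fails when $\dim N\geq2$. Lemma \ref{unique} replaces that step.

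Let $M=D^2\times N$ with $N$ flat. By Lemmas \ref{lensdata} and \ref{jets}, replacing $M$ by $M_1$ inside $\R^2\times N$ produces a complete smooth Riemannian manifold $M_1^{ext}$. Consider two geodesics, one in each space, with the same initial vector at an exterior point. Since the lens data agree, they are in the exterior at the same times and coincide at those times. In particular the two spaces have the same distances between exterior points.

Let $\Psi(x_1,x_2,y)\in M_1^{ext}$ be the point at time $x_1+2$ on the geodesic of $M_1^{ext}$ that starts at $(-2,x_2,y)$ with velocity $\partial/\partial x_1$.

\begin{lemma}
\label{diffeo}
The map $\Psi:\R^2\times N\to M_1^{ext}$ is a diffeomorphism, and is the identity outside the interior of $M$.
\end{lemma}

{\bf Proof:} The second statement follows from the remarks above. They also show that for $x_1>1$ the distance from $\Psi(x_1,x_2,y)$ to the hypersurface $\{x_1=-2\}$ is $x_1+2$. So the geodesics defining $\Psi$ realize the distance to this hypersurface for all time. Hence they have no focal points and no two of them meet. Thus $\Psi$ is an injective local diffeomorphism. It is proper, so it is onto. \qed

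\medskip

Lift $\Psi^*g_1$ to the universal cover $\R^d=\R^2\times\R^{d-2}$, and call the result $g_1$ again. It is Euclidean outside the tube $\mathcal T=D^2\times\R^{d-2}$. A $g_1$ geodesic entering $\mathcal T$ transversally leaves after the Euclidean travel time, and its exit vector differs from the Euclidean one by a deck transformation. This transformation is locally constant on the connected set of entering vectors. It is trivial for short chords, so it is always trivial. Thus $g_1$ geodesics from exterior points agree outside $\mathcal T$ with parametrized straight lines, and the $g_1$ distance between exterior points is Euclidean.

Let $w$ be a Euclidean unit vector whose $\R^2$ component $w_h$ is nonzero. Send the point at time $t$ on each Euclidean chord of $\mathcal T$ with direction $w$ to the point at time $t$ on its partner, and fix all other points. This is a continuous map of $\R^d$ that moves points a bounded distance, so it is onto. Hence every interior point of $\mathcal T$ lies on a unit speed $g_1$ geodesic $\gamma$ with
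\begin{equation}
\label{line}
\gamma(t)=a+tw\ \text{ for }t\notin(0,\ell),\qquad a,\ a+\ell w\in\partial\mathcal T,\qquad\ell\leq 2/|w_h|.
\end{equation}

\begin{lemma}
\label{unique}
For each Euclidean unit vector $v$, the function $\langle\cdot,v\rangle$ on the exterior of $\mathcal T$ has exactly one extension $b_v$ to $\R^d$ that is $1$-Lipschitz for $g_1$.
\end{lemma}

{\bf Proof:} The function is $1$-Lipschitz on the exterior, so it has a $1$-Lipschitz extension. If $b$ is any such extension and $\gamma$ is as in \eqref{line}, then for $0\leq t\leq\ell$ comparison with the two endpoints gives
\begin{equation}
\label{squeeze}
\langle a,v\rangle+t-\ell\,(1-\langle v,w\rangle)\leq b(\gamma(t))\leq\langle a,v\rangle+t .
\end{equation}
So two extensions differ by at most $2(1-\langle v,w\rangle)/|w_h|$. If $v_h\neq0$, take $w=v$. If $v_h=0$, take $w=\cos\varphi\,v+\sin\varphi\,\partial/\partial x_1$ and let $\varphi\to0$. \qed

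\medskip

By uniqueness and the Arzel\`a--Ascoli theorem, $b_{-v}=-b_v$ and $b_v$ depends continuously on $v$. Call a unit speed $g_1$ geodesic $\gamma:\R\to\R^d$ a \emph{$v$-line} if $b_v(\gamma(t))-t$ is constant. Every $v$-line is minimizing.

\begin{lemma}
\label{lines}
Every unit speed $g_1$ geodesic is a $v$-line for some $v$.
\end{lemma}

{\bf Proof:} Fix $p\in\R^d$. If $v_h\neq0$, there is a $v$-line through $p$. It is either a straight line missing the interior of $\mathcal T$, or is given by \eqref{line} and \eqref{squeeze} with $w=v$. By taking limits, there is one for every $v$. It is unique, because the past of one $v$-line through $p$ followed by the future of another is minimizing, and so has no corner. Its velocity at $p$ is therefore a continuous odd function of $v$. By Borsuk's theorem an odd map between spheres of the same dimension is onto. \qed

\medskip

{\bf Proof of Theorem \ref{main}(b):} Let $\bar g$ be the metric on $\R^d$ that is a translate of $g_1$ on each tube $\mathcal T+\mu$, $\mu\in4\Z^2\times\{0\}$, and is Euclidean elsewhere. By Bieberbach's theorem applied to $N$, it is invariant under a lattice of translations of rank $d$. Define $\bar b_v(p)=b_v(p-\mu)+\langle\mu,v\rangle$ on $\mathcal T+\mu$, and $\bar b_v(p)=\langle p,v\rangle$ elsewhere. This function is $1$-Lipschitz for $\bar g$.

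Along every unit speed $\bar g$ geodesic, some $\bar b_v$ increases at unit rate. For a geodesic that stays in one tube this is Lemma \ref{lines}. Any other geodesic has the same velocity $v$ whenever it is outside the tubes, and we use \eqref{squeeze} with $w=v$. So all $\bar g$ geodesics minimize, and $\bar g$ descends to a torus without conjugate points. By \cite{BI} it is flat, and hence so is $M_1^{ext}$.

The variations of $\Psi$ in $x_2$ and $y$ are Jacobi fields along the geodesics defining $\Psi$. They are parallel near $x_1=-2$, so by flatness they are parallel everywhere. Thus $\Psi$ is an isometry. It takes $M$ to $M_1$ and is the identity on the boundary. \qed

\section{Generalizations}
\label{gens}

We first record the local statement contained in the proof of Theorem \ref{main}(a). When all the principal curvatures are positive, it is the lens data form of \cite[Theorem 1.1(i)]{SUV21}. Here all but two of them may be zero or negative.

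\begin{theorem}
\label{local}
Suppose that the second fundamental form of $\partial M$ at $p$ is positive definite on a two dimensional subspace $\Pi$. Let a neighborhood of $p$ in $\partial M$ be identified isometrically with an open subset of $\partial M_1$. If the lens data agree on the inward vectors near the unit circle of $\Pi$, then the identification extends, near $p$, to an isometry between neighborhoods of $p$ in $M$ and in $M_1$.
\end{theorem}

{\bf Proof:} The proof of Lemma \ref{jets} uses only an open set of convex directions at each boundary point, so it applies near $p$. Write both metrics in boundary normal coordinates, with $-r$ the distance to the boundary, and give them a common smooth extension to $r>0$. For small $\mathcal V$, a geodesic as in $(*)$ either misses $\{r<0\}$ or crosses it in a single chord on which the lens data agree. So $(*)$ holds, and Proposition \ref{cont} applies. \qed

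\medskip

For a global result, the geodesics used at an inner level set must get out to the boundary without returning to the unknown region. Convexity of the level sets ensures this.

\begin{theorem}
\label{foliation}
Let $M$ be a compact connected manifold of dimension $d$ with a function $\rho$ satisfying {\rm (P1)}. Suppose that for every $c\in(0,1]$ the second fundamental form of $\rho^{-1}(c)$, as the boundary of $\{\rho\leq c\}$, is everywhere positive semidefinite and of rank at least two. Then $M$ is lens rigid.

If in addition $\rho^{-1}(0)$ has zero $(d-1)$-dimensional Hausdorff measure and no component of $\partial M$ has periodic geodesic flow, then $M$ is scattering rigid.
\end{theorem}

{\bf Proof:} Property (P2) is clear. By Proposition \ref{strip}, the first statement follows once we check (P3). Let $\nu=\nabla\rho/|\nabla\rho|$ and $h=\log|\nabla\rho|$. Along a unit speed geodesic write $\gamma'=u+a\nu$ with $u\perp\nu$. The symmetry of the Hessian of $\rho$ gives $\langle u,\nabla_\nu\nu\rangle=dh(u)$. Hence
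$$a'=\II(u,u)+a\,dh(u)\geq a\,(h\circ\gamma)'-a^2dh(\nu).$$
Suppose that $a>0$ and $\rho=c>0$ at some time. For as long as $a$ stays positive, the geodesic remains in the compact set $\{\rho\geq c\}$, and there
$$(\log a-h\circ\gamma)'\geq-C(\rho\circ\gamma)'.$$
Since $h$ and $\rho$ are bounded on that set, $a$ stays above a positive constant. This gives (P3).

For the second statement we must show that every chord has zero delay. Each component of $\{0<\rho<1\}$ has the form $\Sigma\times(0,1)$ for a component $\Sigma$ of $\partial M$. Let $\mathcal P_\Sigma$ be the set of unit vectors $V$ over this component that are tangent to a level set and have $\II(V,V)>0$. Its fiber over each point is a sphere with a subspace of codimension at least two removed, so $\mathcal P_\Sigma$ is connected. By (P3) each of its vectors is tangent to a chord, and these chords therefore all have the same delay. They include the short chords $\gamma_{V_a}$ at $\Sigma$, as one sees at the point where $\rho$ is least. By Sublemma \ref{delay} this delay is zero.

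A chord that avoids $\rho^{-1}(0)$ is tangent to a level set where $\rho$ is least, and its velocity there lies in the closure of some $\mathcal P_\Sigma$. So it has zero delay too. The unit vectors based on $\rho^{-1}(0)$ form a set of zero $(2d-2)$-dimensional measure, and the space of chords has dimension $2d-2$. Hence the chords avoiding $\rho^{-1}(0)$ are dense, and all delays vanish. \qed

\begin{corollary}
\label{examples}
Let $N$ be a closed connected Riemannian manifold of positive dimension.
\begin{itemize}
\item[(a)] If $D$ is a closed ball in a complete simply connected manifold of nonpositive curvature and dimension at least three, then $D\times N$ is scattering rigid.
\item[(b)] Consider a Euclidean vector bundle of rank at least three over $N$, with any metric connection. Its unit disc bundle, with the connection metric, is lens rigid.
\item[(c)] If $N$ is totally geodesic and of codimension at least three in a manifold of nonpositive curvature, then every embedded closed tube of constant radius about $N$ is lens rigid.
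\end{itemize}
\end{corollary}

{\bf Proof:} In each case let $\rho$ be a multiple of the distance $r$ to the central copy of $N$, and let $n\geq3$ be the codimension of that copy. We check that the level sets have positive semidefinite second fundamental form of rank at least $n-1$.

In (a), the distance spheres in $D$ are strictly convex. The geodesic flow of $\partial D\times N$ is not periodic, for the reason given in Lemma \ref{lensdata}. In (b), the metric is $dr^2+g_N+r^2g_{S^{n-1}}$ with respect to the splitting given by the connection, so $\II=r\,g_{S^{n-1}}$. In (c), the tangent vectors to a level set are the values of Jacobi fields $J$, perpendicular to a normal geodesic, with $J(0)$ tangent and $J'(0)$ normal to $N$. Nonpositive curvature gives
$$\II(J,J)=\langle J',J\rangle(r)\geq\int_0^r|J'|^2\,dt,$$
which is positive when $J'(0)\neq0$. \qed

\end{document}
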